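\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bfC}{{\mathbf C}}
\newcommand{\bfQ}{{\mathbf Q}}
\newcommand{\bfR}{{\mathbf R}}
\newcommand{\bfZ}{{\mathbf Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\frt}{{\mathfrak t}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Map}{\operatorname{Map}}

\title[Quantum moment maps and mass linear functions]{Quantum moment maps and mass linear functions on toric manifolds}
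\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every mass linear function on a smooth polytope is proved to be fully mass linear (Theorem \ref{thm:full}). McDuff and Tolman had obtained this in dimension at most four. The proof rests on a cancellation among the traces of the quantum moment maps attached to the facets. It follows that the isometry group of a toric Fano manifold injects into its symplectomorphism group on $\pi_1$ and on all rational homotopy groups (Theorem \ref{thm:fano}), and that a toric bundle with the cohomology algebra of a product has the Chern classes of a product (Theorem \ref{thm:bundle}). We also prove that products of projective spaces are the only toric manifolds whose Futaki invariant vanishes in every K\"ahler class (Theorem \ref{thm:futaki}).
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an $n$-dimensional torus with Lie algebra $\frt$ and integral lattice $\frt_\bfZ$. A \emph{smooth polytope} is a compact $n$-dimensional polytope
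$$\Delta=\Delta(\kappa)=\{x\in\frt^*\mid \ell_i(x):=\langle\eta_i,x\rangle+\kappa_i\ge0,\ i=1,\dots,N\}$$
such that
\begin{enumerate}
\item each inequality defines a facet $F_i$,
\item the conormals $\eta_i$ of the facets through any vertex form a basis of $\frt_\bfZ$.
\end{enumerate}
We fix the normal fan and let $\kappa$ range over the corresponding open cone $\calC\subset\bfR^N$. The fan defines a projective toric manifold $M$ with invariant divisor classes $D_1,\dots,D_N$, and $\Delta(\kappa)$ is the moment polytope of a K\"ahler form in the class $\omega=\sum\kappa_iD_i$.

Let $b_k\in\frt^*$ be the barycenter of the union of the $k$-dimensional faces, each carrying its lattice measure. Following McDuff and Tolman \cite{MT1}, we call $\xi\in\frt$ \emph{mass linear} if there are constants $\gamma_i$, its \emph{coefficients}, with
\begin{equation}\label{eq:ml}
\langle\xi,b_n\rangle=-\sum_i\gamma_i\kappa_i\qquad\text{for all }\kappa\in\calC .
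\end{equation}
(The sign comes from our use of inward conormals.) Translating $\Delta$ shows that then $\xi=\sum\gamma_i\eta_i$. One calls $\xi$ \emph{fully mass linear} if $\langle\xi,b_0\rangle=\dots=\langle\xi,b_n\rangle$ for all $\kappa\in\calC$. Since $b_0$ is linear in $\kappa$, this implies mass linearity.

Both notions come from the topology of the group $\Symp(M,\omega)$. An integral $\xi$ generates a loop in this group. McDuff and Tolman showed, using Weinstein's action homomorphism \cite{Wei}, that $\xi$ is mass linear if the loop is contractible. Shelukhin \cite{She} showed that contractibility even forces full mass linearity, the differences $\langle\xi,b_k-b_n\rangle$ being characteristic numbers of the loop. This raises the following question, which is taken up in \cite{MT2}.

\begin{problem}[Symplectic version]\label{pb:symp}
Is every mass linear function on a smooth polytope fully mass linear?
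\end{problem}

\noindent The answer is affirmative for $n\le4$ by the classification of mass linear functions in \cite{MT1,MT2}. As far as we know it has remained open for $n\ge5$, where there is no classification.

The number $\langle\xi,b_{n-1}-b_n\rangle$ is a positive multiple of the Futaki invariant of $\xi$, up to a sign convention \cite{Don}. So there is a companion question in K\"ahler geometry.

\begin{problem}[K\"ahler version]\label{pb:kahler}
For which toric manifolds does the Futaki invariant vanish in every K\"ahler class?
\end{problem}

\noindent Ono, Sano and Yotsutani \cite{OSY} answered this for Bott manifolds.

We borrow the language of quantum moment maps and their traces from Futaki and La Fuente-Gravy \cite{FL}. They proved that the trace of the normalized quantum moment map of a Fedosov star product is unchanged when the defining data are deformed within their cohomology classes. The trace is thus a function of the classes, and its first coefficients are among the integral invariants of \cite{Fut}. We study an analogous object as a function of the class, with two differences. We take the trace on the index space of a line bundle rather than in a formal algebra, which allows us to evaluate it outside the K\"ahler cone. We also take the traces of all powers of the quantum moment map.

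For $\kappa\in\bfZ^N$ let $L_\kappa=\calO(\sum\kappa_iD_i)$. The weights of $T$ on $H^p(M,L_\kappa)$ are labelled by lattice points $x\in\frt^*$, in such a way that $H^0(M,L_\kappa)$ is spanned by the points with all $\ell_i(x)\ge0$. The \emph{quantum moment map} $\hat\ell_i$ of $\eta_i$ is the operator which acts on the weight space of $x$ by $\ell_i(x)$. We write $\Tr_\kappa$ for the alternating sum over $p$ of the traces on $H^p(M,L_\kappa)$.

\begin{theorem}\label{thm:full}
Let $\Delta$ be a smooth polytope, let $\gamma\in\bfR^N$ and put $\xi=\sum\gamma_i\eta_i$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\xi$ is mass linear with coefficients $\gamma$.
\item[(b)] $\langle\xi,b_k\rangle=-\sum\gamma_i\kappa_i$ for all $0\le k\le n$ and all $\kappa\in\calC$.
\item[(c)] $\sum\gamma_i\Tr_\kappa(\hat\ell_i)=0$ for all $\kappa\in\bfZ^N$.
\item[(d)] $\sum\gamma_i\Tr_\kappa(s^{\hat\ell_i})=0$ in $\bfR[s,s^{-1}]$ for all $\kappa\in\bfZ^N$.
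\end{enumerate}
These conditions imply
\begin{equation}\label{eq:power}
\sum_i\gamma_iD_i^k=0\quad\text{in }H^{2k}(M;\bfR)\text{ for every }k\ge0 .
\end{equation}
In particular, every mass linear function is fully mass linear.
\end{theorem}

This solves Problem \ref{pb:symp}. The proof also shows that all the invariants of \cite{Fut} vanish on a mass linear function, in every K\"ahler class.

Condition (c) can be tested on line bundles which are not ample, and this leads to our second result. Call $i$ and $j$ \emph{equivalent} if $D_i=D_j$, and let $N_c$ be the size of an equivalence class $c$. The manifold $M$ is the symplectic quotient of $\bfC^N$ by a torus $Z$ which is central in $\widetilde K=\prod_cU(N_c)$. The quotient $K=\widetilde K/Z$ has $T$ as a maximal torus, and is the identity component of the isometry group of the reduced K\"ahler metric \cite{MT1}. The elements of the span of the $\eta_i-\eta_j$, with $i$ equivalent to $j$, are mass linear and are called \emph{inessential}. All other mass linear functions are called \emph{essential}. They exist in every dimension $n\geq3$.

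\begin{theorem}\label{thm:fano}
Suppose that the tangent sheaf $\Theta_M$ has no higher cohomology, as is the case when $M$ is Fano. Then every mass linear function is inessential. Moreover the inclusion
$$K\longrightarrow\Map(M,M)$$
is injective on $\pi_1$ and on $\pi_k\otimes\bfQ$ for all $k$. The same is therefore true of $K\to\Symp(M,\omega)$, for every $\kappa\in\calC$.
\end{theorem}

For these manifolds the kernel of $\pi_1(T)\to\pi_1(\Symp(M,\omega))$ is thus exactly the lattice generated by the $\eta_i-\eta_j$ with $D_i=D_j$. The passage from the absence of essential functions to injectivity on $\pi_1(\Symp)$ is due to McDuff and Tolman \cite{MT1}. The rational statement extends Reznikov's theorem for projective space \cite{Rez}; see \cite{KM} for related results on general Hamiltonian actions.

The cancellation behind Theorem \ref{thm:full} holds in families. By a \emph{toric bundle} we mean a bundle $\pi:E\to B$ with fibre $M$, associated with a principal $T$-bundle over a closed connected manifold.

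\begin{theorem}\label{thm:bundle}
Let $E\to B$ be a toric bundle. Suppose that there is an isomorphism of graded $H^*(B;\bfR)$-algebras
$$H^*(E;\bfR)\cong H^*(B;\bfR)\otimes H^*(M;\bfR)$$
compatible with restriction to the fibre. Then it carries the total Chern class of the vertical tangent bundle to $1\otimes c(M)$.
\end{theorem}

\noindent When $B$ is toric this is a special case of the question of Masuda and Suh \cite{MS}, whether isomorphisms between cohomology rings of toric manifolds preserve Pontryagin classes. Earlier results concern Bott manifolds \cite{CMM} and bundles of projective spaces \cite{CMS}.

Finally we solve Problem \ref{pb:kahler}.

\begin{theorem}\label{thm:futaki}
For a projective toric manifold $M$ the following are equivalent.
\begin{enumerate}
\item[(a)] The Futaki invariant vanishes on $\frt$ for a nonempty open set of K\"ahler classes.
\item[(b)] Every K\"ahler class contains a metric of constant scalar curvature.
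\item[(c)] $M$ is a product of projective spaces.
\end{enumerate}
\end{theorem}

\noindent By \cite{FL}, closedness of the Fedosov star product built from a K\"ahler metric and a nonzero multiple of its Ricci form forces constant scalar curvature. On every toric manifold other than those in (c), such closed star products are therefore confined to a proper algebraic subset of the K\"ahler cone.

Two things are not claimed here. We do not decide whether the loop of an essential mass linear function is contractible in $\Symp(M,\omega)$, and we do not settle the question of Masuda and Suh in general.

The rest of the paper runs as follows. Section 2 collects what we need on toric bundles and the fixed point formula. In Section 3 we vary the class and translate mass linearity into relations in cohomology. In Section 4 we prove the cancellation among traces and deduce the four theorems. Section 5 checks the cancellation on an example and shows why the hypotheses are needed.

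\section{Preliminaries}

Cohomology has real coefficients unless we say otherwise. Standard facts on toric varieties can be found in \cite{CLS}.

For $S\subset\{1,\dots,N\}$ put
$$F_S=\bigcap_{i\in S}F_i,\qquad D_S=\prod_{i\in S}D_i,\qquad \partial_S=\prod_{i\in S}\partial_i,\qquad\text{where }\partial_i=\frac{\partial}{\partial\kappa_i}.$$
We call $S$ a \emph{face} if $F_S\ne\emptyset$, and a \emph{non-face} otherwise. For a face $S$, the $\eta_i$ with $i\in S$ are part of a basis of $\frt_\bfZ$, and $D_S$ is dual to the submanifold $M_S$ lying over $F_S$. For a non-face, $D_S=0$. The $D_i$ generate $H^*(M)$. The linear relations among them are $\sum\langle\eta_i,x\rangle D_i=0$ for $x\in\frt^*$.

If $f$ is a polynomial on $\frt^*$, then $\int_{\Delta(\kappa)}f$ is a polynomial in $\kappa\in\calC$. Moving the facets one at a time gives
\begin{equation}\label{eq:faces}
\partial_S\int_{\Delta}f=\int_{F_S}f ,
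\end{equation}
where the right side is zero for a non-face. The volume of $\Delta$ is $V(\kappa)=\int_Me^\omega$. Hence, for any polynomial $q$ in $N$ variables,
\begin{equation}\label{eq:vol}
q(\partial)V=\int_Mq(D)\,e^{\omega}.
\end{equation}
This calculus goes back to Khovanskii and Pukhlikov \cite{KP}.

Now let $\pi:E\to B$ be a toric bundle. The case where $B$ is a point is allowed. The invariant divisors of the fibres define classes in $H^2(E;\bfZ)$, which we again call $D_i$, and $L_\kappa$ extends to a line bundle with first Chern class $\omega=\sum\kappa_iD_i$. We have
\begin{equation}\label{eq:rel}
D_S=0\ \text{ for non-faces }S,\qquad \sum_i\langle\eta_i,x\rangle D_i=\pi^*\langle c,x\rangle\ \text{ for }x\in\frt^*,
\end{equation}
where $c\in H^2(B)\otimes\frt$ is, up to sign, the Chern class of the principal bundle; see \cite{SU}. The vertical tangent bundle has total Chern class $\prod(1+D_i)$, and we denote its Todd class by $\Td$. We write $\pi_*$ for integration over the fibre.

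\begin{lemma}\label{lem:pairing}
If $a\in H^*(E)$ satisfies $\pi_*(a\,e^\omega)=0$ for all $\kappa\in\bfZ^N$, then $a=0$.
\end{lemma}

\begin{proof}
The expression is a polynomial in $\kappa$, so $\pi_*(a\,m)=0$ for every monomial $m$ in the $D_i$. Choose monomials $m_1,\dots,m_r$ which restrict to a basis of $H^*(M)$. By the Leray--Hirsch theorem they form a basis of $H^*(E)$ over $H^*(B)$. The matrix $(\pi_*(m_jm_k))$ is invertible, because its degree zero part is the intersection matrix of $M$ and the rest is nilpotent. Hence $a=0$.
\end{proof}

The space $H^0(M,L_\kappa)$ has a basis consisting of the monomials $z^\alpha$ in the coordinates of $\bfC^N$ with $\sum\alpha_iD_i=\sum\kappa_iD_i$. The monomial of weight $x$ has $\alpha_i=\ell_i(x)$, so that $\hat\ell_i=z_i\,\partial/\partial z_i$. If $\kappa\in\calC$, the higher cohomology of $L_\kappa$ vanishes.

The circle generated by $\eta_i$ acts on the fibres of $E$. We lift it to $L_\kappa$ so that its generator on cohomology is $\hat\ell_i$. Let
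$$\chi_i(\kappa;s)\in H^{\mathrm{even}}(B)[s,s^{-1}]$$
be the Chern character of the equivariant index of the fibrewise Dolbeault operator with coefficients in $L_\kappa$. If $B$ is a point, then $\chi_i(\kappa;s)=\Tr_\kappa(s^{\hat\ell_i})$. For any $B$ we have $\chi_i(0;s)=1$, because $\calO_M$ has no higher cohomology.

The fixed components of the circle in $M$ are the $M_\tau$, where $\tau$ runs over the faces such that
\begin{equation}\label{eq:fixed}
\eta_i=\sum_{j\in\tau}a_j\eta_j\qquad\text{with all }a_j\ne0 .
\end{equation}
The $a_j$ are integers. The conormal bundle of $M_\tau$ is the sum of the $\calO(-D_j)$ for $j\in\tau$, with weights $a_j$. The weight on $L_\kappa$ along $M_\tau$ is $w_\tau=\kappa_i-\sum_{j\in\tau}a_j\kappa_j$, which is the value of $\ell_i$ where the $\ell_j$, $j\in\tau$, vanish. Put
$$y_j=1-e^{-D_j}.$$
The fixed point formula of Atiyah, Segal and Singer takes the following form in this situation.

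\begin{theorem}[\cite{ASe,ASi}]\label{thm:lefschetz}
As rational functions of $s$ with values in $H^*(B)$,
$$\chi_i(\kappa;s)=\sum_\tau s^{w_\tau}\,\pi_*\Bigl(e^\omega\Td\prod_{j\in\tau}\frac{y_j}{1-s^{a_j}e^{-D_j}}\Bigr),$$
where $\tau$ runs over the faces satisfying \eqref{eq:fixed}.
\end{theorem}

\noindent We have written each term as an integral over the whole fibre. This uses the fact that the Todd class of $M_\tau$ pushes forward to $\Td\cdot\prod_{j\in\tau}y_j$.

\section{Variation formula}

In this section $B$ is a point. For $\xi\in\frt$ put $W_\xi(\kappa)=\int_{\Delta(\kappa)}\langle\xi,x\rangle\,dx$. This is a homogeneous polynomial of degree $n+1$, and $\langle\xi,b_n\rangle=W_\xi/V$. For a polynomial $q$ in $N$ variables define
$$I_q(\xi)=q(\partial)W_\xi-\langle\xi,b_n\rangle\,q(\partial)V .$$
By \eqref{eq:faces}, the monomial $D_S$ gives
\begin{equation}\label{eq:IS}
I_{D_S}(\xi)=\int_{F_S}\langle\xi,x-b_n\rangle .
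\end{equation}
So for the elementary symmetric polynomial $e_p$, the number $I_{e_p}(\xi)$ is a positive multiple of $\langle\xi,b_{n-p}-b_n\rangle$.

For a general symmetric $q$, the number $I_q(\xi)$ is the term linear in $\xi$ of the equivariant characteristic number $\int_Mq(D)e^\omega$, formed with the moment map of mean zero. Up to normalization these are the invariants of \cite{Fut} which appear in the expansions in \cite{FL}. Of this interpretation we use only that $I_{e_1}$ is the Futaki invariant \cite{Don}.

\begin{proposition}\label{prop:var}
If $\xi$ is mass linear with coefficients $\gamma$, then for every polynomial $q$
$$I_q(\xi)=-\int_M\sum_i\gamma_i\frac{\partial q}{\partial D_i}(D)\,e^\omega .$$
\end{proposition}

\begin{proof}
We have $W_\xi=-(\sum\gamma_i\kappa_i)V$. The commutator of $q(\partial)$ with multiplication by $\kappa_i$ is $(\partial q/\partial D_i)(\partial)$. Therefore
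$$q(\partial)W_\xi=\langle\xi,b_n\rangle\,q(\partial)V-\sum_i\gamma_i\frac{\partial q}{\partial D_i}(\partial)V,$$
and \eqref{eq:vol} gives the result.
\end{proof}

\begin{corollary}\label{cor:star}
The coefficients of a mass linear function satisfy
\begin{equation}\label{eq:star}
\sum_{i\in S}\gamma_i\,D_{S\setminus i}=0\qquad\text{for every non-face }S .
\end{equation}
\end{corollary}

\begin{proof}
Take $q=D_S$. By \eqref{eq:IS} we have $I_q(\xi)=0$. So the left side of \eqref{eq:star} pairs to zero with $e^\omega$ for all $\kappa\in\calC$, and hence for all $\kappa$. Apply Lemma \ref{lem:pairing}.
\end{proof}

Next we vary the class in the direction of $c_1=\sum D_i$.

\begin{proposition}\label{prop:flow}
Let $U\subset\calC$ be a nonempty open set.
\begin{enumerate}
\item[(a)] If $\int_Mc_1^n\ne0$ and $I_{e_1}(\xi)=0$ on $U$, then $\xi$ is mass linear.
\item[(b)] If $I_{e_1}(\xi)=0$ on $U$ for every $\xi\in\frt$, then $\int_Mc_1^n\ne0$.
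\end{enumerate}
\end{proposition}

\begin{proof}
Put $\calD=\partial_1+\dots+\partial_N$. Then $I_{e_1}(\xi)=V\cdot\calD(W_\xi/V)$. So $I_{e_1}(\xi)$ vanishes on $U$ if and only if the rational function $\langle\xi,b_n\rangle$ is annihilated by $\calD$.

(a) Apply $\calD^n$ to $W_\xi=\langle\xi,b_n\rangle V$. By \eqref{eq:vol},
$$\calD^nW_\xi=\langle\xi,b_n\rangle\int_Mc_1^n .$$
The left side is a linear function of $\kappa$.

(b) Let $\mathbf 1=(1,\dots,1)$ and $\phi_i=\ell_i(b_n)$. By hypothesis $b_n(\kappa+t\mathbf 1)=b_n(\kappa)$, so $\phi_i(\kappa+t\mathbf 1)=\phi_i(\kappa)+t$. Since $\ell_i$ vanishes on $F_i$ and $\partial_i\ell_i=1$,
$$\partial_i(V\phi_i)=\partial_i\int_\Delta\ell_i=V .$$
Substitute $\kappa+t\mathbf 1$ for $\kappa$ and write $V_t=V(\kappa+t\mathbf 1)$. We obtain
$$(\partial_iV_t)(\phi_i+t)+V_t\,\partial_i\phi_i=V_t .$$
This is an identity of polynomials in $t$ whose coefficients are rational functions of $\kappa$.

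Let $k$ be the degree of $V_t$ in $t$. Its leading coefficient is $\calD^kV/k!$, a nonzero homogeneous polynomial of degree $n-k$. The coefficient of $t^{k+1}$ in the identity gives $\partial_i\calD^kV=0$. As this holds for every $i$, the polynomial $\calD^kV$ is constant. Thus $k=n$ and $\int_Mc_1^n=\calD^nV\neq0$.
\end{proof}

\section{Quantum moment map}

A \emph{circuit} is a set $S$ such that $\{\eta_i\}_{i\in S}$ is minimally linearly dependent. Every circuit is a non-face. An element $i\in S$ is \emph{removable} if $S\setminus i$ is a face.

If $\tau$ satisfies \eqref{eq:fixed}, then either $\tau=\{i\}$, or $i\notin\tau$ and $\tau\cup\{i\}$ is a circuit in which $i$ is removable. Conversely, every circuit in which $i$ is removable arises in this way. Different facet circles therefore share circuits, and the next lemma shows that they see a shared circuit with the same weights.

\begin{lemma}\label{lem:circuit}
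Let $S$ be a circuit which has a removable element. Then there is a relation $\sum_{j\in S}\lambda_j\eta_j=0$, with nonzero integer coefficients, in which $\lambda_i=1$ for every removable $i$.
\end{lemma}

\begin{proof}
The relation is unique up to scale, and all its coefficients are nonzero. Choose a removable $i$ and normalize by $\lambda_i=1$. The $\lambda_j$ are then integers, since the $\eta_j$ with $j\in S\setminus i$ are part of a lattice basis. If $i'$ is also removable, the same argument shows that $\lambda_i/\lambda_{i'}$ is an integer. Hence $\lambda_{i'}=\pm1$.

To find the sign, fix $\kappa\in\calC$. The affine function $\sum_{j\in S}\lambda_j\ell_j$ is constant. On $F_{S\setminus i}$ it equals $\ell_i$, which is positive there because $F_S=\emptyset$. On $F_{S\setminus i'}$ it equals $\lambda_{i'}\ell_{i'}$, and $\ell_{i'}$ is positive there. So $\lambda_{i'}=1$.
\end{proof}

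We can now prove the cancellation. Its last step, the comparison of a Laurent polynomial with a rational function at $s=0$ and $s=\infty$, is the device of Atiyah and Hirzebruch \cite{AH}.

\begin{theorem}\label{thm:cancel}
Let $E\to B$ be a toric bundle, and let $\gamma_1,\dots,\gamma_N\in H^{\mathrm{even}}(B)$ satisfy \eqref{eq:star} in $H^*(E)$. Then
$$\sum_i\gamma_i\,\chi_i(\kappa;s)=0\quad\text{for all }\kappa\in\bfZ^N,\qquad\quad\sum_i\gamma_iD_i^k=0\quad\text{for all }k\ge0 .$$
\end{theorem}

\begin{proof}
Let $S$ be a circuit with a removable element. Take $\lambda$ from Lemma \ref{lem:circuit}, and put $\lambda\cdot\kappa=\sum_{j\in S}\lambda_j\kappa_j$ and
$$\Phi_S=(1-s^{-1})\prod_{j\in S}\frac{y_j/D_j}{1-s^{-\lambda_j}e^{-D_j}}\ \in\ H^*(E)\otimes\bfR(s).$$
Here $y_j/D_j$ denotes the power series $1-D_j/2+\cdots$.

Let $i\in S$ be removable. For $\tau=S\setminus i$ we have $a_j=-\lambda_j$ and $w_\tau=\lambda\cdot\kappa$. Since $D_iD_{S\setminus i}=0$, we may set $D_i=0$ in the $i$-th factor of $\Phi_S$ when we multiply by $D_{S\setminus i}$. That factor then becomes $(1-s^{-1})^{-1}$, because $\lambda_i=1$. Hence
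$$\prod_{j\in S\setminus i}\frac{y_j}{1-s^{-\lambda_j}e^{-D_j}}=D_{S\setminus i}\,\Phi_S .$$
If $i\in S$ is not removable, then $D_{S\setminus i}=0$. So Theorem \ref{thm:lefschetz} can be rewritten as
$$\chi_i(\kappa;s)=\pi_*\Bigl(e^\omega\Td\frac{y_i}{1-se^{-D_i}}\Bigr)+\sum_{S\ni i}s^{\lambda\cdot\kappa}\,\pi_*\bigl(e^\omega\Td\,\Phi_S\,D_{S\setminus i}\bigr),$$
where $S$ runs over the circuits which contain $i$ and have some removable element.

Multiply by $\gamma_i$ and sum over $i$. Neither $\Phi_S$ nor $\lambda\cdot\kappa$ depends on $i$. The total contribution of $S$ therefore contains the factor $\sum_{i\in S}\gamma_iD_{S\setminus i}$, which is zero by \eqref{eq:star}. Only the first terms remain. Since $1-se^{-D_i}=(1-s)+sy_i$ and $y_i$ is nilpotent, we obtain a finite sum
\begin{equation}\label{eq:final}
\sum_i\gamma_i\chi_i(\kappa;s)=\sum_{k\ge1}\frac{(-s)^{k-1}}{(1-s)^k}\,\pi_*\Bigl(e^\omega\Td\sum_i\gamma_iy_i^k\Bigr).
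\end{equation}
The left side is a Laurent polynomial in $s$. The right side is regular at $s=0$ and tends to zero as $s\to\infty$. Hence both sides vanish, which is the first assertion.

The functions $s^{k-1}(1-s)^{-k}$ are linearly independent, having poles of different orders at $s=1$. So each coefficient on the right of \eqref{eq:final} vanishes, for all $\kappa\in\bfZ^N$. By Lemma \ref{lem:pairing} and the invertibility of $\Td$, we get $\sum\gamma_iy_i^k=0$ for $k\ge1$. As $D_i=-\log(1-y_i)$, it follows that $\sum\gamma_iD_i^k=0$ for $k\ge1$. The case $k=0$ is the first assertion for $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
Assume (a). By Corollary \ref{cor:star} we can apply Theorem \ref{thm:cancel} with $B$ a point. This gives (d) and \eqref{eq:power}. Differentiating (d) at $s=1$ gives (c).

Assume (c), and let $\kappa\in\calC\cap\bfZ^N$. Then the sum of $\sum\gamma_i\ell_i$ over the lattice points of $\Delta(\kappa)$ is zero. Replace $\kappa$ by $m\kappa$, divide by $m^{n+1}$ and let $m\to\infty$. We find
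$$W_\xi+\Bigl(\sum\gamma_i\kappa_i\Bigr)V=\int_{\Delta(\kappa)}\sum\gamma_i\ell_i=0 .$$
The left side is a polynomial which vanishes at all integral points of an open cone. So it is identically zero, which is (a).

Clearly (b) implies (a). Conversely, assume (a). A symmetric polynomial $q$ is a polynomial in the power sums $p_k=\sum D_i^k$, $k\geq1$. The derivation $\sum\gamma_i\,\partial/\partial D_i$ sends $p_k$ to $k\sum\gamma_iD_i^{k-1}$, which is zero in $H^*(M)$ by \eqref{eq:power}. Hence it also sends $q$ to a polynomial which is zero in $H^*(M)$. By Proposition \ref{prop:var}, $I_q(\xi)=0$ for all symmetric $q$. Taking $q=e_{n-k}$ gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
Identify $H^*(E)$ with $H^*(B)\otimes H^*(M)$, and write $\bar D_i$ for the divisor classes of $M$. Since $H^1(M)=0$, we have
$$D_i=1\otimes\bar D_i+\gamma_i\otimes1\qquad\text{with }\gamma_i\in H^2(B).$$
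Let $\delta$ be the derivation which acts on $H^p(B)\otimes H^*(M)$ as multiplication by $p/2$. Then $\delta D_i=\gamma_i$. Applying $\delta$ to the relations $D_S=0$ gives \eqref{eq:star}. By Theorem \ref{thm:cancel},
$$\delta\Bigl(\sum_iD_i^k\Bigr)=k\sum_i\gamma_iD_i^{k-1}=0\qquad(k\ge1).$$
So $\sum D_i^k$ lies in $1\otimes H^*(M)$. Restricting to the fibre shows that it equals $1\otimes\sum\bar D_i^k$. The vertical Chern classes are universal polynomials in these power sums.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
If $M$ is Fano, then $\Theta_M\cong\Omega^{n-1}_M\otimes K_M^{-1}$ has no higher cohomology by the Bott--Steenbrink--Danilov vanishing theorem \cite[Theorem 9.3.1]{CLS}; compare \cite{BB}. In general the Euler sequence
$$0\to\calO^{\oplus(N-n)}\to\bigoplus_j\calO(D_j)\to\Theta_M\to0$$
shows that our hypothesis is equivalent to
\begin{equation}\label{eq:vanish}
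H^p(M,\calO(D_j))=0\qquad\text{for all }p>0\text{ and all }j .
\end{equation}
Fix a K\"ahler class $\omega_0$ and put $\deg D_i=\int_MD_i\,\omega_0^{n-1}>0$. A monomial in $H^0(M,\calO(D_j))$ is of one of two kinds. Either it is a single variable $z_i$ with $D_i=D_j$, or it involves only variables $z_i$ with $\deg D_i<\deg D_j$.

\smallskip
\emph{Step 1: mass linear functions.} Let $\gamma\in\bfR^N$ satisfy \eqref{eq:star}. For an equivalence class $c$ put $\Gamma_c=\sum_{i\in c}\gamma_i$. By Theorem \ref{thm:cancel}, condition (c) of Theorem \ref{thm:full} holds, and we apply it to $L_\kappa=\calO(D_j)$.

By \eqref{eq:vanish}, $\Tr_\kappa(\hat\ell_i)$ is the sum of the exponents $\alpha_i$ over the monomials $z^\alpha$ of class $D_j$. It depends only on the equivalence class of $i$, since exchanging two equivalent variables permutes these monomials. It equals $1$ if $D_i=D_j$. If $D_i\ne D_j$, it is zero unless $\deg D_i<\deg D_j$. So if $c$ is the class of $j$, condition (c) expresses $\Gamma_c$ as a linear combination of the $\Gamma_{c'}$ of smaller degree. By induction on the degree, $\Gamma_c=0$ for all $c$. With Corollary \ref{cor:star}, this shows that every mass linear function is inessential.

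\smallskip
\emph{Step 2: the fundamental group.} The map $\frt_\bfZ=\pi_1(T)\to\pi_1(K)$ is onto. Its kernel is generated by the coroots, which are the $\eta_i-\eta_j$ with $D_i=D_j$. Suppose that the loop of $\xi\in\frt_\bfZ$ is contractible in $\Map(M,M)$. Then the toric bundle $E\to S^2$ with this clutching function is fibre homotopy trivial. So there is an isomorphism as in Theorem \ref{thm:bundle}, with integer coefficients.

Let $\epsilon$ generate $H^2(S^2;\bfZ)$, and write $D_i=\bar D_i+\gamma_i\epsilon$ with $\gamma_i\in\bfZ$. The coefficients of $\epsilon$ in the relations \eqref{eq:rel} show that $\gamma$ satisfies \eqref{eq:star} in $H^*(M)$, and that $\sum\gamma_i\eta_i=\pm\xi$. By Step 1 the integers $\gamma_i$ sum to zero over each equivalence class. Hence $\xi$ lies in the coroot lattice, and its loop is contractible in $K$.

\smallskip
\emph{Step 3: higher homotopy groups.} For $k\ge2$ we have $\pi_k(K)\otimes\bfQ=\pi_k(\widetilde K)\otimes\bfQ$. This vanishes unless $k=2d-1$ with $d\ge2$. An element of $\pi_{2d-1}(\widetilde K)$ defines vector bundles $V_c$ of rank $N_c$ over $S^{2d}$, and it is torsion if and only if $\ch_d(V_c)=0$ for all $c$.

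Suppose that such an element has finite order in $\pi_{2d-1}(\Map(M,M))$. After passing to a multiple, the associated bundle $E\to S^{2d}$ with fibre $M$ is fibre homotopy trivial. Pull it back to the bundle of complete flags in all the $V_c$. There it becomes a toric bundle which satisfies the hypothesis of Theorem \ref{thm:bundle}. This pull-back is injective on cohomology. Hence the vertical Todd class of $E$ is $1\otimes\Td(M)$.

The line bundle $\calO(D_j)$ is $\widetilde K$-equivariant, being defined by a character of $Z$. So it extends to $E$. The extension has first Chern class $1\otimes\bar D_j$, because $H^2(S^{2d})=0$. By the index theorem for families, its index bundle has $\ch_d=0$.

By \eqref{eq:vanish}, this index bundle is associated with the representation $H^0(M,\calO(D_j))$ of $\widetilde K$. Let $c$ be the class of $j$. The two kinds of monomials split the index bundle as $V_c^*\oplus R$, where $R$ is associated with a representation of the factors $U(N_{c'})$ of smaller degree. If $\ch_d(V_{c'})=0$ for all those $c'$, then our element projects to a torsion element of the homotopy group of their product. In that case $\ch_d(R)=0$, and so $\ch_d(V_c)=0$. Induction on the degree completes the proof.
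\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:futaki}]
Products of Fubini--Study metrics show that (c) implies (b). The Futaki invariant obstructs constant scalar curvature, so (b) implies (a).

Assume (a). By the two parts of Proposition \ref{prop:flow}, every $\xi\in\frt$ is mass linear. It is a theorem of McDuff and Tolman \cite{MT1} that $\Delta$ is then a product of simplices. Here is a short derivation from our results.

The map sending $\xi$ to its coefficients $\gamma$ is linear and injective. By \eqref{eq:power} with $k=1$, its image lies in the $n$-dimensional space of vectors $(\langle\eta_i,x\rangle)_i$ with $x\in\frt^*$. So every such vector satisfies \eqref{eq:star}.

Fix a vertex $F_\sigma$. For $i\notin\sigma$ let $J_i$ be the set of $j\in\sigma$ such that $(\sigma\setminus j)\cup\{i\}$ is a face. The sets $J_i$ partition $\sigma$, because each edge through $F_\sigma$ has exactly one other endpoint. Integrate \eqref{eq:star} over $M$ for the non-face $S=\sigma\cup\{i\}$. This gives $\gamma_i+\sum_{j\in J_i}\gamma_j=0$ for all the above $\gamma$, that is,
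$$\eta_i=-\sum_{j\in J_i}\eta_j\qquad(i\notin\sigma).$$
In the lattice coordinates $\ell_j$, $j\in\sigma$, the inequalities defining $\Delta$ are therefore $\ell_j\ge0$ and $\sum_{j\in J_i}\ell_j\le\text{const}$. So $\Delta$ is a product of standard simplices, and (c) holds.
\end{proof}

\section{Computations by hand}

The first example is one of the essential mass linear functions found in \cite{MT1}. It shows how higher cohomology defeats Step 1 in the proof of Theorem \ref{thm:fano}.

\begin{example}
Let $M$ be the $\mathbf P^2$-bundle over $\mathbf P^1$ with conormals
$$\eta_1=(-1,-1,0),\quad\eta_2=(1,0,0),\quad\eta_3=(0,1,0),$$
$$\eta_4=(0,0,1),\quad\eta_5=(-1,-2,-1).$$
The minimal non-faces are $\{1,2,3\}$ and $\{4,5\}$. We have
$$D_1=u,\quad D_2=u+v,\quad D_3=u+2v,\quad D_4=D_5=v,\qquad v^2=0 .$$
Take $\gamma=(1,-2,1,0,0)$. Then
$$D_2D_3-2D_1D_3+D_1D_2=(1-2+1)u^2+(3-4+1)uv=0 .$$
So \eqref{eq:star} holds for the minimal non-faces, and hence for all non-faces by the Leibniz rule. By Theorems \ref{thm:cancel} and \ref{thm:full}, $\xi=-3\eta_2$ is mass linear. It is essential, since the inessential functions are the multiples of $\eta_4-\eta_5$. The identity \eqref{eq:power} reads
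$$u^k-2(u^k+ku^{k-1}v)+(u^k+2ku^{k-1}v)=0 .$$

For $L_\kappa=\calO(D_1)$, the space $H^0$ is spanned by $z_1$, and $H^1$ is spanned by $z_3/(z_4z_5)$. Hence
$$\Tr_\kappa(s^{\hat\ell_1})=s-1,\qquad\Tr_\kappa(s^{\hat\ell_2})=0,\qquad\Tr_\kappa(s^{\hat\ell_3})=1-s,$$
in agreement with Theorem \ref{thm:full}(d). Without the contribution of $H^1$, condition (c) would force $\gamma_1=0$.
\end{example}

\begin{example}
The relations \eqref{eq:power} do not characterize mass linearity. Take the hexagon with conormals $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$, and let $\gamma_i=\langle\eta_i,x\rangle$ with $x\ne0$. Then $\sum\gamma_i=0$ and $\sum\gamma_iD_i=0$. Also $\sum\gamma_iD_i^2=0$, because every $D_i$ has self-intersection $-1$. But $M$ is Fano and the $D_i$ are pairwise distinct. By Theorem \ref{thm:fano} there is no nonzero mass linear function.
\end{example}

\begin{example}
Smoothness, which entered through Lemma \ref{lem:circuit}, is needed for \eqref{eq:power}. Take the triangle with conormals $\eta_1=(1,0)$, $\eta_2=(-1,-2)$, $\eta_3=(0,1)$, so that $\eta_1+\eta_2+2\eta_3=0$. The functions $\ell_1$, $\ell_2$, $2\ell_3$ are a common multiple of the barycentric coordinates, so they have the same integral over $\Delta$. Thus $\gamma=(1,0,-2)$ satisfies \eqref{eq:ml} with $\xi=\eta_1-2\eta_3$, although $\sum\gamma_i\ne0$.
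\end{example}

\end{document}
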